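# Exact large deviations at speed $N^2$ for Brownian particles with asymmetric collisions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider $N$ ordered Brownian particles whose collision local times are shared between neighbours in proportions $p$ and $1-p$, with $p\ne1/2$. Slowing the whole system down on the hydrodynamic scale has probability of order $e^{-cN^2}$. We prove a full large deviation principle at this speed for the space-time height function, from any bounded initial profile, and compute the rate function exactly for every such $p$. It is the integral of a convex function of the gradient, given by a linear integral equation with the Poisson kernel on a circular arc. At the hydrodynamic speed this function vanishes with exponent $5/2$ and with the universal constant predicted by Derrida and Lebowitz. The proof combines a convex relaxation of the collision dynamics with a queueing model on a torus. Exchanging the two directions of the torus replaces a Bethe ansatz with complex roots by a small perturbation of one with real roots.

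## 1. Introduction

We study the large deviations, as $N\to\infty$, of the system
$$X_j(t)=x_j+B_j(t)+pL_{j-1}(t)-qL_j(t),\qquad 1\le j\le N. \tag{1.1}$$
The $B_j$ are independent standard Brownian motions, $p=1-q\in[0,1]$, and $X_1\le\dots\le X_N$. The local time $L_j$ is continuous and nondecreasing, starts at $0$, and grows only when $X_j=X_{j+1}$. We set $L_0=L_N=0$. There is a unique solution for every choice of continuous driving paths [HR, KPS].

Suppose $\kappa=p-q>0$. In equilibrium with mean gap $u$, the particles travel at speed $\kappa/u$. The hydrodynamic equation for the height function
$$h^N(t,x)=N^{-1}X_{\lceil Nx\rceil}(Nt)$$
is therefore $\partial_th\,\partial_xh=\kappa$. One particle can push all those above it, so speeding the system up has probability $e^{-O(N)}$. Slowing it down requires acting on a positive fraction of the particles. This paper determines the cost of doing so.

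### 1.1. Background

The system (1.1) was studied by Karatzas, Pal and Shkolnikov [KPS] and is Bethe integrable [SS]. For $p\in\{0,1\}$ it is Brownian last-passage percolation [WFS]. Banerjee, Budhiraja and Rudzis established well-posedness of the infinite system [BBR1] and its weakly asymmetric convergence to the Kardar–Parisi–Zhang (KPZ) equation [BBR2].

Two large deviation speeds are characteristic of the KPZ class. For the totally asymmetric exclusion process (TASEP), the speed $N$ principle proposed by Jensen and Varadhan [V] was completed by Quastel and Tsai [QT]. See [DDV] for the directed landscape, and [W] for one-point upper tails of (1.1) with $p=1$.

At speed $N^2$, Olla and Tsai [OT] obtained non-matching process-level bounds for TASEP. The closest exact process-level result I know is that of de Gier, Kenyon and Watson [GKW] on the five-vertex model, a discrete relative of the totally asymmetric case. For partial asymmetry, a one-point lower tail from step initial data was found in [DLM] for the stochastic six-vertex model. Analogous rate functions exist in first-passage percolation [BGS, Ve], but are not explicit.

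In physics, Derrida and Lebowitz [DL] used the Bethe ansatz to compute the large deviations of the TASEP current on a ring. They found a $5/2$ power law, which is expected to be universal [DA, LK].

### 1.2. Goals and challenges

The goal is a process-level principle at speed $N^2$ with an exact rate function, at every asymmetry. There are two obstacles when $0<p<1$.

First, collisions transmit influence in both directions, and there is no last-passage formula. One needs another way to assemble local deviations into a global one.

Second, the tilted generator is not self-adjoint. Its Bethe roots are expected to fill a complex curve that is itself one of the unknowns. For the asymmetric six-vertex model, such condensation is assumed in the physics literature [BS], whereas rigorous treatments such as [DKKMT] concern real roots. The five-vertex model is special because its Bethe equations decouple.

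### 1.3. Contributions

Theorem 2.2 is the large deviation principle, with rate $\iint J(\partial_th,\partial_xh)$ and $J$ given by (2.3). Theorem 2.3 proves the $5/2$ law with its exact constant for every $p\neq 1/2$, and gives an elementary formula for $p=1$. Corollary 2.4 transfers the principle to the infinite system of [BBR1] when $p>1/2$. To my knowledge, this is the first exact process-level rate function at speed $N^2$ for a partially asymmetric particle system.

### 1.4. Proof techniques

Section 3 uses geometrically weighted averages of the positions, as in [BBR1], together with the least-element description of reflected processes [CY]. It defines a local cost by the probability that a supersolution exists near a plane. This cost is convex by Gaussian log-concavity. A different use of log-concavity for lower tails appears in [DLM].

Sections 4 and 5 contain the exact computation. We approximate (1.1) by a series of $q$-boson queues and exchange the two directions of a torus, as in the quantum transfer matrix method [Su]. The exchange alone does not make the roots real. However, the transfer operators commute, so the eigenvalue we need can be measured by inserting a small density of these queues into a reference system whose roots are real.

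Section 6 identifies the local cost, and Section 7 proves the large deviation principle.

## 2. The large deviation principle and its rate function

Fix $p\in(1/2,1]$ and put $\sigma=q/p\in[0,1)$, so that $\kappa=(1-\sigma)/(1+\sigma)$. We use $0^0=1$. The case $p<1/2$ follows from the reflection $X_j\mapsto-X_{N+1-j}$.

Let $\mathcal P(\varphi)=(1-\sigma^2)/(1-2\sigma\cos\varphi+\sigma^2)$. For $\alpha\in(0,\pi)$ and continuous $f$, let $\mathcal Rf$ be the solution $\psi$ of
$$\psi(\varphi)=f(\varphi)+\frac1{2\pi}\int_{-\alpha}^{\alpha}\mathcal P(\varphi-\varphi')\psi(\varphi')\,d\varphi',\qquad|\varphi|\le\alpha. \tag{2.1}$$
The integral operator is a strict contraction in the supremum norm, so $\mathcal R$ is given by a Neumann series. Write $e_k(\varphi)=e^{ik\varphi}$ and $\langle f,g\rangle=\frac1{2\pi}\int_{-\alpha}^\alpha fg$, without complex conjugation. The numbers
$$G_{jk}(\alpha)=\langle e_j,\mathcal Re_k\rangle \tag{2.2}$$
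are real and symmetric in $j,k$, and $G_{01}>0$ by Lemma 4.1. Define
$$F(s)=\sup_{0<\alpha<\pi}\Big\{-\frac{s\,G_{11}}{G_{01}^2}-\frac{G_{12}}{2G_{01}^3}\Big\},\qquad J(v,u)=\frac{F(uv)}{u^2}\quad(u>0), \tag{2.3}$$
and set $J(v,0)=\infty$.

Fix $T>0$ and let $D=(0,T)\times(0,1)$. Let $\mathcal H$ be the Polish space of measurable functions $D\to[-\infty,\infty]$, modulo null sets, with metric $d(h,g)=\iint_D|\arctan h-\arctan g|$. Infinite values are needed because upward motion is free at speed $N^2$.

We assume that the initial profiles $h^N(0,\cdot)$ are deterministic, uniformly bounded, and converge almost everywhere to a nondecreasing function $h_0$. Each $h\in\mathcal H$ is extended by $h(t,\cdot)=h_0$ for $t\le0$.

**Definition 2.1.** A function $h\in\mathcal H$ is *admissible* if it is nondecreasing in $x$ and there is $a\in L^2$ such that, for every $M\in\mathbb R$, the function $h\wedge M$ is integrable and satisfies $\partial_t(h\wedge M)\ge-a$ in distributions on $(-1,T)\times(0,1)$.

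For admissible $h$, each $h\wedge M$ has locally bounded variation. Hence $h$ has an approximate gradient $\nabla h=(\partial_th,\partial_xh)$ almost everywhere on $\{h<\infty\}$ [AFP, Theorem 3.83]. Set
$$I(h)=\iint_{D\cap\{h<\infty\}}J(\partial_th,\partial_xh)\,dt\,dx$$
for admissible $h$, and $I(h)=\infty$ otherwise.

**Theorem 2.2.** *The sequence $h^N$ satisfies the large deviation principle in $\mathcal H$ with speed $N^2$ and good rate function $I$.*

**Theorem 2.3.** *The function $J$ is jointly convex and nonincreasing in each variable. The function $F$ is finite and vanishes exactly on $[\kappa,\infty)$. Moreover:*

1. *The map $s(\alpha)=-G_{02}/G_{01}^2$ is an increasing bijection from $(0,\pi)$ to $(-\infty,\kappa)$, and*
$$F(s(\alpha))=\frac{2G_{11}G_{02}-G_{01}G_{12}}{2G_{01}^4}.$$
2. *As $s\uparrow\kappa$,*
$$F(s)\sim\frac{2\sqrt3}{5\pi}\,\kappa^{-3/2}(\kappa-s)^{5/2}.$$
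3. *As $s\to-\infty$, $F(s)=s^2/2+\pi^2/6+o(1)$.*
4. *If $p=1$ and $s=\beta\cot\beta$ with $\beta\in(0,\pi)$, then $F(s)=\frac{\beta}{2\pi}\big(s^2-s+\frac{\beta^2}3\big)$.*

The constant $2\sqrt3/(5\pi)$ is the one found in [DL]. Part 3 recovers the action density $v^2/2+\pi^2/(6u^2)$ of non-colliding Brownian motions [GZ].

**Corollary 2.4.** *Let $p\in(1/2,1)$. For each $N$, take a solution of the infinite version of (1.1), indexed by $j\ge1$, with $\sigma^kL_k(t)\to0$ as $k\to\infty$ for all $t$. If its lowest $N$ particles start as above, then their height function satisfies the same principle.*

The condition on the local times is (L.2) of [BBR1]. It holds for the approximative solutions considered there.

## 3. Supersolutions and the cost of a square

This section replaces (1.1) by linear inequalities and uses them to define a local cost. Integer parts are omitted where harmless.

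### 3.1. Weighted averages

Extend $(B_k)$ to an infinite independent sequence and define
$$W_j=(1-\sigma)\sum_{k\ge j}\sigma^{k-j}B_k,\qquad Y_{N+1}=N^4+W_{N+1},\qquad Y_j=(1-\sigma)X_j+\sigma Y_{j+1}.$$
Write $\mathcal DS_j=S_j-pS_{j-1}-qS_{j+1}$. Since $(1-\sigma)p=\kappa$, the local times telescope:
$$Y_j=Y_j(0)+W_j+\kappa L_{j-1}\quad(1\le j\le N),\qquad \mathcal DY_j=\kappa(X_j-X_{j-1})\quad(2\le j\le N). \tag{3.1}$$

Let $\Omega_N$ be the event that $|B_k(t)|\le N^2+k$ for all $k$ and all $t\le N(T+1)$. Its complement has probability at most $e^{-cN^3}$. The comparison estimates [BBR1, Lemmas 3.4 and 4.2] give
$$|X_j|\le\max_i|x_i|+2\sum_{i\le N}\sup|B_i|.$$
Thus on $\Omega_N$, for large $N$, the sequence $Y_j$ is nondecreasing in $j$, and $X_j\le Y_j\le X_{j+\sqrt N}+1$ for $j\le N-\sqrt N$. With $y^N(t,x)=N^{-1}Y_{\lceil Nx\rceil}(Nt)$, we get
$$d(h^N,y^N)\to0\ \text{ uniformly on }\Omega_N,\qquad y^N(0,\cdot)\to h_0\ \text{ a.e.} \tag{3.2}$$

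A *supersolution* on $\{i_1,\dots,i_2\}\times[t_1,t_2]$ is a family of real functions $S_j(t)$, not necessarily continuous, such that each $S_j-W_j$ is nondecreasing and $\mathcal DS_j\ge0$ for $i_1<j<i_2$. By (3.1), $Y$ is a supersolution.

The operator $\mathcal D$ annihilates constants, annihilates $j\mapsto\sigma^{n-j}$ for $j<n$, and maps $j\mapsto j$ to $\kappa$. Also,
$$\gamma_i(j)=\sigma^{(i-j)^+}\quad\text{satisfies}\quad0\le\gamma_i\le1,\qquad\mathcal D\gamma_i=\kappa\mathbf 1_{\{i\}}. \tag{3.3}$$
So a violation of $\mathcal DS_i\ge0$ by at most $e$ is repaired by adding $e\gamma_i/\kappa$.

**Lemma 3.1.** *Let $n\le N$, and let $S$ be a supersolution on $\{1,\dots,n\}\times[0,t_2]$ with $S(0)\ge Y(0)$ and $S_n\ge Y_n$. Then $S\ge Y$.*

*Proof.* Let $m_j=\sup_t(Y_j-S_j)^+$, so that $m_1=m_n=0$. Suppose $Y_j(t)>S_j(t)$. Then $L_{j-1}(t)>0$. At the first time $s$ when $L_{j-1}$ reaches this value, we have $\mathcal DY_j(s)=0$ and $(Y_j-S_j)(s)\ge(Y_j-S_j)(t)$. Hence $m_j\le pm_{j-1}+qm_{j+1}$. This is impossible at the smallest index where $m$ attains a positive maximum. ∎

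**Lemma 3.2.** *Divide a rectangle by a grid with $a$ ranges of indices and $b$ time intervals. Suppose $\mathcal Dg\ge0$ and each piece carries a supersolution within uniform distance $e$ of $g$. Then the rectangle carries a supersolution within $Ce(a+b)$ of $g$, where $C=C(p)$.*

*Proof.* Concatenate the given functions, adding $2ek$ on the $k$th time interval. All new jumps in time are upward. The inequality $\mathcal DS\ge0$ can fail only at the first and last index of each range, and by at most $2e$. Repair it using (3.3). ∎

Let $\omega(f,r)$ denote the modulus of continuity of $f$ at scale $r$ on the time interval under consideration.

**Lemma 3.3.** *Given $T',\varepsilon,A>0$, the following holds for all small $\delta$ and then all large $m$. For any $m$ consecutive indices and any time interval of length at most $T'm$,*
$$\mathbb P\Big(\sum_j\omega(W_j,\delta m)^2>\varepsilon m^3\Big)\le e^{-Am^2}.$$

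*Proof.* By Jensen's inequality, every seminorm satisfies
$$\sum_j\|W_j\|^2\le\sum_kc_k\|B_k\|^2,\qquad 0\le c_k\le1,\quad\sum_kc_k=m. \tag{3.4}$$
The reflection principle gives $\mathbb E\exp(c\,\omega(B_k,\delta m)^2/(\delta m))\le C/\delta$. By independence, the probability in question is at most $(C/\delta)^me^{-c\varepsilon m^2/\delta}$. ∎

### 3.2. The local cost

For $v\in\mathbb R$ and $u\ge0$, let $\mathcal E_m(v,u,\varepsilon)$ be the event that a given square, with $m$ indices and duration $m$, carries a supersolution within $\varepsilon m$ of $vt+uj$. By Helly's selection theorem, this is a closed condition on $(W,v,u)$. Its probability does not depend on the position of the square. Define
$$\mathcal J_\varepsilon(v,u)=\inf_{m\ge1}\big\{-m^{-2}\log\mathbb P(\mathcal E_m(v,u,\varepsilon))\big\},\qquad\mathcal J=\sup_{\varepsilon>0}\mathcal J_\varepsilon .$$

These events are preserved when nonincreasing functions are added to the $B_k$. They are therefore positively correlated. To see this, condition on finitely many increments over a dyadic grid, apply Harris's inequality, and use martingale convergence.

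**Lemma 3.4.** *The function $\mathcal J$ is convex, lower semicontinuous, and nonincreasing in each variable. For every $\varepsilon>0$,*
$$\liminf_{m\to\infty}m^{-2}\log\mathbb P(\mathcal E_m(v,u,\varepsilon))\ge-\mathcal J(v,u). \tag{3.5}$$

*Proof.* Cover a large square by squares of a fixed side. Positive correlation and Lemma 3.2 give
$$\limsup_{m\to\infty}\big\{-m^{-2}\log\mathbb P(\mathcal E_m(v,u,C\varepsilon))\big\}\le\mathcal J_\varepsilon(v,u).$$
This proves (3.5). It also shows that replacing $\inf_m$ by $\limsup_m$ does not change $\mathcal J$.

The set of $(W,v,u)$ for which $\mathcal E_m$ holds is convex. Gaussian measures are log-concave [Bo], so $-\log\mathbb P(\mathcal E_m)$ is convex in $(v,u)$, and hence so is $\mathcal J$.

Monotonicity follows by adding to $S$ a linear function with nonnegative slopes. Lower semicontinuity follows from $\mathcal E_m(v',u',\varepsilon)\subset\mathcal E_m(v,u,\varepsilon+|v-v'|+|u-u'|)$. ∎

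## 4. The integral equation

We record the properties of (2.1) needed later. For real $k$, put $\psi_k=(\mathcal Re_k)(\alpha)$. Set
$$\chi=\frac{G_{11}}{G_{01}},\qquad\vartheta=-\frac{G_{11}}{G_{01}^2},\qquad\Gamma=\frac{G_{12}}{2G_{01}^3},\qquad s=-\frac{G_{02}}{G_{01}^2}.$$
These functions are real analytic in $\alpha$, as one sees by rescaling the interval in (2.1). Primes denote derivatives in $\alpha$.

**Lemma 4.1.**

1. *We have $\pi G_{jk}'=\operatorname{Re}(\psi_j\psi_k)$ and $\pi(j+k)G_{jk}=\operatorname{Im}(\psi_j\psi_k)$. Also $G_{01}>0$.*
2. *As $\beta=\pi-\alpha\to0$, we have $\Gamma\to0$ and*
$$s=\kappa\beta\cot\beta+O(\beta^3),\qquad\vartheta=-\frac\beta\pi(1-\beta\cot\beta)+O(\beta^5).$$
*Both error terms vanish identically if $\sigma=0$.*
3. *As $\alpha\to0$, we have $s\to-\infty$ and $\Gamma-\vartheta^2/2\to-\pi^2/6$.*
4. *The function $G_{00}$ increases strictly from $0$ to $\infty$, the function $\chi=\operatorname{Re}\psi_1/\psi_0$ decreases strictly from $1$ to $0$, and $\vartheta$ increases strictly from $-\infty$ to $0$. Moreover $\Gamma'=s\vartheta'$.*
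5. *We have $G_{01}+\langle e_1,\mathcal R(i\varphi)\rangle=\chi G_{00}$.*

*Proof.* (1) Consider (2.1) and (2.2) on a general interval. Differentiating the Neumann series shows that the derivative of $G_{jk}$ in the right endpoint is $(\mathcal Re_j)(\mathcal Re_k)/2\pi$, evaluated there. At the left endpoint the sign is reversed. The values at $\pm\alpha$ are complex conjugates, which gives the first identity. Translating the interval by $t$ multiplies $G_{jk}$ by $e^{i(j+k)t}$, which gives the second.

On odd functions, the integral operator has kernel proportional to $\mathcal P(\varphi-\varphi')-\mathcal P(\varphi+\varphi')\ge0$ on $(0,\alpha)^2$. Hence $\operatorname{Im}\psi_1\ge\sin\alpha>0$. Since $\psi_0\ge1$, we get $G_{01}>0$.

(2) For $k=0,1,2$, extend $\psi=\mathcal Re_k$ to the circle by (2.1). Let $A$ be the complementary arc, of length $2\beta$. With convolution normalized by $1/2\pi$,
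$$\psi-\mathcal P*\psi=e_k-\mathcal P*(\mathbf 1_A\psi).$$
The Fourier coefficients of $\mathcal P$ are $\sigma^{|m|}$. Therefore $\int_A\psi=2\pi\mathbf 1_{k=0}$, and
$$\psi=\frac{e_k}{1-\sigma^k}+\text{const}-\mathcal G*(\mathbf 1_A\psi),\qquad\mathcal G=\sum_{m\ne0}\frac{\sigma^{|m|}e_m}{1-\sigma^{|m|}},$$
where the first term is omitted for $k=0$. Since $\mathcal G$ is smooth and even, the last term oscillates on $A$ by $O(\beta^3\sup_A|\psi|)$. It follows that
$$\psi_0=\frac\pi\beta+O(\beta^2),\qquad\psi_k=\frac{(-1)^k}{1-\sigma^k}\Big(e^{-ik\beta}-\frac{\sin k\beta}{k\beta}\Big)+O(\beta^4)\quad(k=1,2),$$
with no errors if $\sigma=0$. Substitute these into the second identity of (1).

(3) The Neumann series gives $G_{00}\sim\alpha/\pi$ and $G_{jk}=G_{00}\big(1-(j+k)^2\alpha^2/6+O(\alpha^3)\big)$. Both claims follow.

(4) The two identities in (1) give $\chi=\operatorname{Re}\psi_1/\psi_0$ and
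$$G_{00}'=\frac{\psi_0^2}\pi,\qquad\chi'=-\frac{\operatorname{Im}\psi_1}{\psi_0},\qquad\vartheta'=\frac{|\psi_1|^2}{\pi G_{01}^2},\qquad\frac{\Gamma'}{\vartheta'}=-\frac{\operatorname{Im}\psi_2}{2G_{01}\operatorname{Im}\psi_1}=s.$$
The endpoint values follow from the expansions above.

(5) Differentiate the second identity of (1) in $k$ at $k=0$, for $j=1$ and for $j=0$. With $z=(\mathcal R\varphi)(\alpha)\in\mathbb R$, this gives
$$\pi\big(G_{01}+\langle e_1,\mathcal R(i\varphi)\rangle\big)=z\operatorname{Re}\psi_1,\qquad\pi G_{00}=z\psi_0.\qquad∎$$

For $\theta<0$ and $u>0$, define $\Lambda(\theta,u)=u^{-2}\Gamma(\alpha)$, where $\alpha$ solves $\vartheta(\alpha)=u\theta$. This function is continuous, and (2.3) reads
$$J(v,u)=\sup_{\theta<0}\{\theta v-\Lambda(\theta,u)\}. \tag{4.1}$$

## 5. Queues on a torus

This section introduces a discrete-time approximation of (1.1) on a ring and computes its exponential growth rate. Throughout, $\theta<0$ is fixed and $[k]=1+\sigma+\dots+\sigma^{k-1}$, with $[0]=0$.

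### 5.1. The queueing chain

A *configuration* is an increasing sequence $(x_j)_{j\in\mathbb Z}$ with $x_{j+n}=x_j+\ell$. Regard it as the arrival times at a queue that works at speed $[k]$ when it holds $k$ customers. Let the departure times be a configuration $y$ with $y_j>x_j$. The queue length is $k(z)=\#\{j:x_j\le z<y_j\}$, and the work done on customer $j$ is
$$\xi_j=\int_{y_{j-1}}^{y_j}[k(z)]\,dz=f_j(y_j)-f_j(y_{j-1}),\qquad f_j(z)=\sum_{i\ge0}\sigma^i(z-x_{j+i})^+. \tag{5.1}$$
Put $l_j=f_{j+1}(y_j)/p\ge0$. If $l_{j-1}>0$, the queue is busy throughout $(y_{j-1},y_j)$. Hence
$$y_j=x_j+\xi_j+pl_{j-1}-ql_j,\qquad l_{j-1}>0\ \Longrightarrow\ y_j-y_{j-1}\le\xi_j. \tag{5.2}$$

Conversely, let $\xi$ be positive and $n$-periodic. Since $f_j$ is convex, (5.1) determines $y_j$ as a nondecreasing $1$-Lipschitz function of $y_{j-1}$. The values of $y_0$ for which $y_n=y_0+\ell$ thus form an interval. This interval is nonempty if $\sum_{j=1}^n\xi_j<\ell$, because $y_n-y_0\le\sum_{j=1}^n\xi_j$ for $y_0\ge x_n$, while $y_n-y_0\to\infty$ as $y_0\to-\infty$.

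The map $y\mapsto\xi$ is Lipschitz, with Jacobian
$$\prod_{j=1}^n[k(y_j-)]-\prod_{j=1}^n[k(y_j-)-1]. \tag{5.3}$$
By the area formula, the interval of solutions has at most one point for almost every $\xi$.

The *queueing chain* draws independent exponential variables $\xi_1,\dots,\xi_n$ of rate $\lambda$ at each step and moves from $x$ to $y$. It is killed if there is no solution. Take $\lambda^2$ to be an integer, and let $\tilde X_j(t)$ be the position after $\lambda^2t$ steps, minus $\lambda t$.

For $n$-point subsets $x,y$ of $\mathbb R/\ell\mathbb Z$ and any $\lambda\ge0$, define
$$T_\lambda(x,y)=\sum_k\ \prod_{z\in y}[k(z-)]\ \exp\int_0^\ell\big(\theta k(z)-\lambda[k(z)]\big)\,dz.$$
The sum is over functions $k:\mathbb R/\ell\mathbb Z\to\mathbb Z_{\ge0}$ that jump by $+1$ on $x$ and by $-1$ on $y$. The space of $n$-point subsets has Lebesgue measure $\ell^n/n!$. The kernel is bounded below by a positive constant. For large $\ell$ it is bounded above by $2(1-\sigma)^{-n}$, so its Hilbert–Schmidt norm satisfies
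$$\|T_\lambda\|_{HS}\le2\,\big(\ell/(1-\sigma)\big)^n/n!. \tag{5.4}$$
By Jentzsch's theorem [Sc, Theorem V.6.6], the spectral radius $r_{n,\ell}(\lambda)$ is a simple eigenvalue, strictly dominant in modulus. Its eigenfunction is bounded between two positive constants.

The next lemma is a periodic form of the parameter symmetry in [P].

**Lemma 5.1.** *The operators $T_\lambda$ commute. In particular, they share their positive eigenfunction $\Psi$.*

*Proof.* On vectors indexed by queue lengths, let $\mathsf a_i$ add a customer to queue $i$, and let $\mathsf d_i$ remove one with weight $[k_i]$. Put
$$H_{\lambda\mu}=\mathsf d_1\mathsf a_2+\theta(k_1+k_2)-\lambda[k_1]-\mu[k_2].$$
Expanding in the term $\mathsf d_1\mathsf a_2$ shows that $(T_\lambda T_\mu)(x,w)$ is the trace of the evolution generated by $H_{\lambda\mu}$ over $[0,\ell]$, with $\mathsf a_1$ inserted at the points of $x$ and $\mathsf d_2$ at those of $w$. This trace is a sum of finite-dimensional traces, one for each initial value of $k_1+k_2$. Define
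$$U=\sum_{m\ge0}c_m(\mathsf a_1\mathsf d_2)^m,\qquad c_0=1,\qquad[m+1]c_{m+1}=(\lambda-\mu\sigma^m)c_m.$$
It commutes with $\mathsf a_1$ and $\mathsf d_2$, and is unipotent for each fixed $k_1+k_2$. The matrix element of the identity $H_{\mu\lambda}U=UH_{\lambda\mu}$ from $(k,l+m)$ to $(k+m,l)$ reduces to
$$c_{m+1}\big([l][k+m+1]-[k][l+m+1]\big)=c_m\big(\lambda([l]-[k])-\mu([l+m]-[k+m])\big).$$
Both sides equal $c_m(\lambda-\mu\sigma^m)([l]-[k])$. So the trace is symmetric in $\lambda$ and $\mu$. ∎

Weight a step of the chain by $\exp(\theta\sum_{j=1}^n(y_j-x_j))=\exp(\theta\int_0^\ell k)$. By (5.3) and the identity $[k+1]=1+\sigma[k]$, the weighted transition kernel is $\lambda^n(T_\lambda-e^{(\theta-\lambda)\ell}T_{\sigma\lambda})$. Consequently, for almost every $x$,
$$\mathbb E_x\Big[e^{\theta\sum_{j=1}^n(\tilde X_j(t)-\tilde X_j(0))}\,\Psi(\tilde X(t)+\lambda t);\ \text{not killed}\Big]=e^{nt\Lambda_{n,\ell,\lambda}}\Psi(x), \tag{5.5}$$
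where
$$\Lambda_{n,\ell,\lambda}=\frac{\lambda^2}n\log\Big(\lambda^n\big(r_{n,\ell}(\lambda)-e^{(\theta-\lambda)\ell}r_{n,\ell}(\sigma\lambda)\big)\Big)-\lambda\theta.$$

**Proposition 5.2.** *Given $\theta<0$ and $u>0$, there is $C$ with the following property. For every large $\lambda$ there are pairs $(n,\ell)$, with $n$ arbitrarily large, such that*
$$|\ell/n-u|+|\Lambda_{n,\ell,\lambda}-\Lambda(\theta,u)|\le C/\lambda.$$

The proof occupies the rest of this section.

### 5.2. Exchanging the two directions

Fix $\lambda$ and $\zeta=e^a>0$. Arrange $M$ queues in a cycle. For $\varepsilon=1/m$ with $m$ dividing $M$, set $\lambda_i=\lambda$ at every $m$th queue and $\lambda_i=0$ elsewhere. For $\varepsilon=0$, set all $\lambda_i=0$ and $m=1$.

Let $H_K$ be the matrix $\sum_{i=1}^M(\zeta\,\mathsf d_i\mathsf a_{i+1}-\lambda_i[k_i])$ on states with $K$ customers. It is irreducible, with nonnegative off-diagonal entries. Let $E_{M,K}$ be its Perron eigenvalue, and note that $E_{M,K}\le\zeta M/(1-\sigma)$. Define
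$$\Pi_\ell(a,\varepsilon)=\frac1\ell\max_n\big\{na+(1-\varepsilon)\log r_{n,\ell}(0)+\varepsilon\log r_{n,\ell}(\lambda)\big\},\qquad\hat\Pi_M=\frac1M\max_K\{\theta K+E_{M,K}\}.$$

**Lemma 5.3.** *The limits $\lim_{\ell\to\infty}\Pi_\ell$ and $\lim_{M\to\infty}\hat\Pi_M$ exist and have a common value $\Pi(a,\varepsilon)$.*

*Proof.* Let $A_n=\zeta^{nm}T_{\lambda_1}\cdots T_{\lambda_m}$, acting on $n$-point subsets. By Lemma 5.1, the largest spectral radius of the $A_n$ is $e^{m\ell\Pi_\ell}$.

Expand $\operatorname{Tr}e^{\ell H_K}$ as an integral over periodic trajectories. In each of these, the same number $n$ of customers crosses every bond of the cycle. Given the crossing times, the weight factorizes over the queues. Thus
$$Z:=\sum_Ke^{\theta\ell K}\operatorname{Tr}e^{\ell H_K}=\sum_n\operatorname{Tr}A_n^{M/m}\qquad(M\ge2m).$$
The squared moduli of the eigenvalues of $A_n$ sum to at most $\|A_n\|_{HS}^2$. With (5.4), this gives $Z\le\exp((M-2m)\ell\Pi_\ell+C\ell)$, where $C$ does not depend on $M$ or $\ell$. Letting $\ell\to\infty$ in each term of the first sum yields
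$$M\hat\Pi_M\le(M-2m)\liminf_\ell\Pi_\ell+C.$$

In the other direction, $\operatorname{Tr}e^{\ell H_K}\le2^{M+K}e^{\ell E_{M,K}}$. Also $\hat\Pi_M\ge0$, and $\theta K+E_{M,K}\le\theta K/2$ when $K\ge CM$. Hence $Z\le\exp(M\ell\hat\Pi_M+C'M)$ for large $\ell$. Letting $M\to\infty$ in each term of the second sum yields
$$\Pi_\ell\le\liminf_M\hat\Pi_M+C'/\ell.$$
The two inequalities prove the lemma. ∎

### 5.3. The Bethe ansatz

The eigenfunctions below are those of the inhomogeneous $q$-boson system [WW]. For $\varepsilon=0$ we use the convexity argument of Yang and Yang [YY]; the resulting equation for the root density appears in [BIK]. Put
$$b(\varphi)=\log(1+\lambda e^{-i\varphi}/\zeta)\quad(|\varphi|<\pi),\qquad c(\alpha,\zeta)=\zeta\langle e_1,\mathcal Rb\rangle.$$

**Lemma 5.4.** *Fix $\lambda$, a bound $d_0<\infty$, and a compact range of $\zeta$. There is $C$ such that, for all small $\varepsilon$, if $M\to\infty$ and $K/M\to G_{00}(\alpha)\le d_0$, then*
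$$\limsup\big|E_{M,K}/M-\zeta G_{01}(\alpha)+\varepsilon c(\alpha,\zeta)\big|\le C\varepsilon^2.$$

*Proof.* **Step 1: eigenfunctions.** List the positions of the customers as $1\le m_1\le\dots\le m_K\le M$. For complex $w_1,\dots,w_K$, set
$$f(\mathbf m)=\sum_{\pi\in S_K}\operatorname{sgn}(\pi)\prod_{j<k}(w_{\pi k}-\sigma w_{\pi j})\ \prod_{j=1}^K\ \prod_{1\le i<m_j}\frac{w_{\pi j}+\lambda_i}\zeta.$$
Let $\nabla_jf=\zeta f(\dots,m_j+1,\dots)-\lambda_{m_j}f$. This multiplies each summand by $w_{\pi j}$. Pairing permutations shows that $\nabla_jf=\sigma\nabla_{j+1}f$ when $m_j=m_{j+1}$. So the sum of $\nabla_jf$ over the $k$ customers of one queue is $[k]$ times its last term.

Hence $H_K^{\top}f=(\sum_jw_j)f$, provided $f(m_1,\dots,m_{K-1},M+1)=f(1,m_1,\dots,m_{K-1})$. This holds term by term if
$$\prod_{i=1}^M\frac{w_j+\lambda_i}\zeta\ \prod_{k\ne j}\frac{w_j-\sigma w_k}{w_k-\sigma w_j}=(-1)^{K-1}\qquad\text{for all }j.$$
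Let $\Theta(\varphi)=\int_0^\varphi\mathcal P$, so that $e^{i\Theta(\varphi)}=(e^{i\varphi}-\sigma)/(1-\sigma e^{i\varphi})$. With $w_j=\zeta e^{i\varphi_j}$, it suffices to solve
$$\varphi_j+\frac1M\sum_k\Theta(\varphi_j-\varphi_k)-i\varepsilon b(\varphi_j)=\frac{2\pi}M\Big(j-\frac{K+1}2\Big),\qquad1\le j\le K. \tag{5.6}$$

**Step 2: real roots for $\varepsilon=0$.** The left side of (5.6) is now the gradient of a uniformly convex function on $\mathbb R^K$. So there is a unique real solution $\varphi^0$, and it is symmetric under reflection.

The function $z(\varphi)=\varphi+M^{-1}\sum_k\Theta(\varphi-\varphi_k^0)$ is odd, with $1\le z'\le C$ and $|z''|\le C$. Since $z(\pi)=\pi(1+K/M)$, all roots satisfy $|\varphi_j^0|\le\pi-1/C$.

Pass to a subsequence along which $\varphi_K^0\to\alpha'$ and $z'\to\psi$ uniformly. The values $z(\varphi^0_j)$ have spacing $2\pi/M$, so $M^{-1}\sum_j\delta_{\varphi_j^0}$ converges to $\psi\,d\varphi/2\pi$ on $[-\alpha',\alpha']$. The formula for $z'$ then gives $\psi=\mathcal R1$. Comparing total masses gives $\alpha'=\alpha$. Thus $M^{-1}\sum_j\zeta e^{i\varphi_j^0}\to\zeta G_{01}(\alpha)$.

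**Step 3: perturbation.** At $\varepsilon=0$, the Jacobian of (5.6) is $\mathrm{Id}+\Delta$, where
$$(\Delta\eta)_j=M^{-1}\sum_k\mathcal P(\varphi_j^0-\varphi_k^0)(\eta_j-\eta_k).$$
Its inverse is a stochastic matrix, so it has norm $1$ on $\ell^\infty$. On a complex $\ell^\infty$-ball of fixed radius around $\varphi^0$, the maps in (5.6) are holomorphic, with derivatives up to second order bounded independently of $M$. The contraction principle therefore gives, for small $\varepsilon$, a solution
$$\varphi=\varphi^0+i\varepsilon\eta+O(\varepsilon^2),\qquad(\mathrm{Id}+\Delta)\eta=b(\varphi^0),$$
unique in a fixed neighbourhood of $\varphi^0$.

The functions $g=b+M^{-1}\sum_k\mathcal P(\cdot-\varphi_k^0)\eta_k$ are bounded and equicontinuous on $[-\pi+1/C,\pi-1/C]$, and $\eta_j=g(\varphi_j^0)/z'(\varphi_j^0)$. By Step 2, every limit of $g$ equals $\mathcal Rb$ on $[-\alpha,\alpha]$. Hence $M^{-1}\sum_j\zeta e^{i\varphi^0_j}\eta_j\to c(\alpha,\zeta)$. This proves the stated estimate with $\sum_jw_j$ in place of $E_{M,K}$.

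**Step 4: this is the Perron eigenvalue.** The bounds above are uniform when $(\sigma,\lambda)$ is replaced by $(\sigma',\lambda')\in[0,\sigma]\times[0,\lambda]$. For fixed $M,K$, the sum $\sum_jw_j$ is real analytic in $(\sigma',\lambda')$ by the implicit function theorem. So is the simple eigenvalue $E_{M,K}$.

At $(0,0)$ we have $\varphi_j=2\pi(j-\frac{K+1}2)/(M+K)$. By the Vandermonde identity, $f$ is then a nonzero multiple of
$$\prod_{j<k}\sin\frac{\pi(m_k+k-m_j-j)}{M+K}>0.$$
So $\sum_jw_j=E_{M,K}$ at $(0,0)$. Near this point $f\ne0$, and simplicity of the eigenvalue forces the same equality. Analyticity extends it to $(\sigma,\lambda)$. ∎

*Proof of Proposition 5.2.* Choose $\alpha$ with $\vartheta(\alpha)=u\theta$, and set $\zeta=e^a=1/(uG_{01}(\alpha))$. Then
$$\theta=-\zeta\chi=-u\zeta^2G_{11},\qquad\Lambda(\theta,u)=\tfrac12u\zeta^3G_{12}. \tag{5.7}$$
Fix $\lambda>2\zeta$. Only bounded ratios $K/M$ matter in $\hat\Pi_M$. By Lemmas 5.3 and 5.4, there is $\alpha_1\in(\alpha,\pi)$ such that, for $a'$ near $a$,
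$$\Pi(a',\varepsilon)=\max_{[0,\alpha_1]}\big\{\theta G_{00}+e^{a'}G_{01}-\varepsilon c(\cdot,e^{a'})\big\}+O(\varepsilon^2).$$
The derivative of $\theta G_{00}+\zeta G_{01}$ is $\psi_0^2(\theta+\zeta\chi)/\pi$, so its unique maximizer is our $\alpha$. Evaluating all coefficients there, we obtain
$$\Pi(a',\varepsilon)=\theta G_{00}+\zeta G_{01}+(a'-a)/u-\varepsilon c+o(|a'-a|+\varepsilon). \tag{5.8}$$

Take $\varepsilon=1/m$ with $m$ even, and let $n=n(\ell)$ attain the maximum in $\Pi_\ell(a,\varepsilon)$. Write $r=r_{n,\ell}$. Then
$$\Pi_\ell(a',\varepsilon')\ge\Pi_\ell(a,\varepsilon)+(a'-a)\frac n\ell+\frac{\varepsilon'-\varepsilon}\ell\log\frac{r(\lambda)}{r(0)}.$$
Use this at $(a\pm\varepsilon,\varepsilon)$, $(a,0)$ and $(a,2\varepsilon)$. By (5.8), as $\ell\to\infty$ and then $\varepsilon\to0$,
$$\frac n\ell\to\frac1u,\qquad\frac1\ell\log\frac{r(\lambda)}{r(0)}\to-c,\qquad\frac1\ell\log r(\lambda)\to\theta G_{00}+\zeta G_{01}-\frac au-c.$$
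Now $b=\log\lambda-a-i\varphi+\log(1+\zeta e_1/\lambda)$. Lemma 4.1(5) and (5.7) therefore give
$$\frac1n\log\big(\lambda^nr(\lambda)\big)\to-u\zeta\big\langle e_1,\mathcal R\log(1+\zeta e_1/\lambda)\big\rangle=\frac\theta\lambda+\frac{\Lambda(\theta,u)}{\lambda^2}+O(\lambda^{-3}).$$
Finally, (5.4) gives $e^{(\theta-\lambda)\ell}r(\sigma\lambda)\le2e^{-\lambda\ell+\ell/(1-\sigma)}$. For large $\lambda$ this is exponentially smaller than $r(\lambda)$. Taking $\varepsilon$ small in terms of $\lambda$, and then $\ell$ large, proves the proposition. ∎

## 6. Proof of Theorem 2.3

We compare the queueing chain with the events of Section 3 in both directions, uniformly in the number of particles.

Let $V_j(t)$ be the sum of the variables $\xi_j-1/\lambda$ over the first $\lambda^2t$ steps, interpolated linearly and extended periodically in $j$. Set
$$\tilde W_j=(1-\sigma)\sum_{i\ge0}\sigma^iV_{j+i},\qquad\tilde Y_j=(1-\sigma)\sum_{i\ge0}\sigma^i\tilde X_{j+i}.$$
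By (5.2), the process $\tilde Y_j-\tilde W_j$ increases by $\kappa l_{j-1}$ at each step. Also $\mathcal D\tilde Y_j=\kappa(\tilde X_j-\tilde X_{j-1})\ge0$.

**Proposition 6.1.** *For $\theta<0$ and $u>0$, we have $\sup_v\{\theta v-\mathcal J(v,u)\}=\Lambda(\theta,u)$. Consequently $\mathcal J=J$.*

*Proof.* **Step 1: the inequality $\le$.** Suppose $\mathcal J=\mathcal J(v,u)<\infty$. Fix $\varepsilon>0$, and choose $m$ with $\mathbb P(\mathcal E_m(v,u,\varepsilon))>e^{-m^2(\mathcal J+\varepsilon)}$.

If $W'$ is uniformly close to $W$ and $S$ is a supersolution for $W$, then $S+W'-W$ becomes a supersolution for $W'$ after a small repair by (3.3). So $\mathcal E_m(v,u,2\varepsilon)$ contains a neighbourhood of $\mathcal E_m(v,u,\varepsilon)$. By Donsker's theorem, for all large $n$ and $\lambda$ it holds for the field $\tilde W$ with probability at least $e^{-m^2(\mathcal J+\varepsilon)}$.

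Cover $\{1,\dots,n\}\times[0,t]$ by squares of side $m$, where $m$ divides $t$. Require this event on every square, and require all service variables to be at most $\varepsilon$. By Harris's inequality, for large $\lambda$ this has probability at least
$$\exp\big(-t(n+m)(\mathcal J+\varepsilon)-\varepsilon nt\big).$$

Concatenate the supersolutions as in Lemma 3.2 and extend by $S_{j+n}=S_j+nu$. Repair all interface indices $i\in\mathbb Z$, using $\gamma_i-\mathbf 1_{i\le0}$ so that the sum converges. This raises $S_{j+n}-S_j$ by a constant at most $C\varepsilon n$. If $\ell/n\ge u+(C+2)\varepsilon$, we can add a linear function of $j$ and a constant to obtain
$$S_{j+n}=S_j+\ell,\qquad\mathcal DS\ge2\kappa\varepsilon,\qquad S(0)\ge\tilde Y(0),\qquad S_j(t)\le\tilde Y_j(0)+(v+C\varepsilon)t+C_{m,\ell}.$$

The chain is not killed, since $n\varepsilon<\ell$. We claim that $\tilde Y\le S$. At the first step where this fails, let $j$ maximize the periodic sequence $\tilde Y-S$. Then $l_{j-1}>0$ at that step, so $\mathcal D\tilde Y_j\le\kappa\varepsilon$ by (5.2). But at a maximum $\mathcal D\tilde Y_j\ge\mathcal DS_j\ge2\kappa\varepsilon$, a contradiction.

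Averaged over a period, $\tilde Y$ and $\tilde X$ have the same displacement. Letting $t\to\infty$ in (5.5) thus gives
$$\Lambda_{n,\ell,\lambda}\ge\theta(v+C\varepsilon)-(1+m/n)(\mathcal J+\varepsilon)-\varepsilon.$$
Apply Proposition 5.2 at $(\theta,u')$ with $u'>u$. Let $n\to\infty$, $\lambda\to\infty$, $\varepsilon\to0$ and $u'\downarrow u$, in that order. We obtain $\Lambda(\theta,u)\ge\theta v-\mathcal J(v,u)$.

**Step 2: selecting a profile.** We turn to the reverse inequality. Write $\Lambda=\Lambda(\theta,u)$. Constants $C$ now depend only on $p,\theta,u$.

Fix $\varepsilon>0$. Choose $\tau$, the reciprocal of an integer, so small that a Brownian bridge of duration $\tau$ stays in $[-\varepsilon,\varepsilon]$ with probability at least $e^{-\varepsilon\tau}$. Take $\lambda$ large with $\lambda^2\tau$ an integer, and take $(n,\ell)$ from Proposition 5.2 with $n$ large.

Let $\Xi=\sum_{j=1}^n(\tilde X_j(n)-\tilde X_j(0))$. By (5.5), some initial configuration satisfies
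$$\mathbb E[e^{\theta\Xi};\ \text{not killed}]\ge e^{n^2(\Lambda-\varepsilon)}.$$
The process $\sum_{j=1}^n(\tilde X_j-V_j)$ is nondecreasing, and $\mathbb E\exp(2\theta\sum_jV_j(n))\le e^{2\theta^2n^2}$. So we may restrict the expectation to $|\Xi|\le Cn^2$. We may also restrict to $|\sum_jV_j(t)|\le n^4$ at all *grid times* $t\in\tau\mathbb Z\cap[0,n]$, since this fails with probability at most $e^{-n^3}$. The displacements of $\tilde Y$ at grid times are then bounded by a polynomial in $n$.

Round $\tilde Y_1,\dots,\tilde Y_n$ down to multiples of $\varepsilon n$ at grid times. At each time the rounded sequence is monotone, with $O(1/\varepsilon)$ jumps. Thus there are only $e^{O(n\log n)}$ rounded profiles. Choose the one, $g$, that contributes most to the expectation, and extend it by $g_{j+n}=g_j+\ell$. Let $\bar g(t)$ be its mean over $1\le j\le n$, and put $v=(\bar g(n)-\bar g(0))/n$. Then $|v|\le C$.

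Let $\mathcal A(g,e)$ be the event that there is a family $S$, defined at grid times, with
$$S_{j+n}=S_j+\ell,\qquad S-\tilde W\ \text{nondecreasing in time},\qquad\mathcal DS\ge0,\qquad|S-g|\le e.$$
Taking $S=\tilde Y$ shows that
$$\mathbb P(\mathcal A(g,\varepsilon n))\ge\exp\big(n^2(\Lambda-\theta v-C\varepsilon)\big). \tag{6.1}$$

**Step 3: Gaussian increments.** The event $\mathcal A$ is decreasing in the $n^2/\tau$ grid increments of $V$. These are centred gamma variables of shape $k=\lambda^2\tau$ and variance $\tau$.

The standardized gamma density is $c_k(1+z/\sqrt k)^{k-1}e^{-z\sqrt k}$ for $z>-\sqrt k$, where $c_k\to(2\pi)^{-1/2}$. Using $\log(1-y)\le-y-y^2/2-y^3/3$, we see that on $z\le0$ it is at most $1+o(1)$ times the normal density, uniformly as $k\to\infty$. Together with the central limit theorem, this bounds its distribution function everywhere by $1+o(1)$ times the normal one.

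The same bound holds for expectations of nonnegative decreasing functions. Replacing one increment at a time, we find that for large $\lambda$, (6.1) remains true with $V_j=B_j$ for $1\le j\le n$, after enlarging $C$.

**Step 4: flattening the profile.** For Gaussian increments, $\mathbb P(\mathcal A(g,e))$ is log-concave in $g$, because the constraints are linear. It is invariant under adding constants and under shifting the index. Averaging the $n$ shifts shows that (6.1) holds for the profile $\bar g(t)+j\ell/n$.

Extend $\bar g$ by $\bar g(t+n)=\bar g(t)+vn$. Rotating the noise increments cyclically by a grid time $t_0$ preserves their law. If $S$ works for the original increments, use $S(t_0+t)$ for $t\le n-t_0$, and $S(t_0+t-n)+vn+2\varepsilon n$ afterwards. This works for the rotated increments and the profile $\bar g(t_0+t)+j\ell/n$, with tolerance $3\varepsilon n$. Averaging over $t_0$ shows that the lower bound (6.1) holds for $\mathcal A(vt+j\ell/n,3\varepsilon n)$.

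**Step 5: continuous time.** Require all Brownian bridges of $B_1,\dots,B_n$ between grid times to stay in $[-\varepsilon,\varepsilon]$. This is independent of the increments and has probability at least $e^{-\varepsilon n^2}$. Interpolate $S-\tilde W$ linearly. Then $\mathcal DS\ge-2\varepsilon$, which is repaired by adding $2\varepsilon j/\kappa$.

For $j\le n$ we have $W_j-\tilde W_j=\sigma^{n+1-j}(W_{n+1}-\tilde W_{n+1})$. This difference is annihilated by $\mathcal D$. Outside an event of probability $e^{-cn^3}$, it is at most $1$ in absolute value for $j\le m:=n-\sqrt n$. Adding it to $S$ shows that $\mathcal E_m(v,u,C\varepsilon)$ holds. Therefore
$$\mathcal J_{C\varepsilon}(v,u)\le\theta v-\Lambda+C\varepsilon.$$
Let $\varepsilon\to0$ along a sequence on which $v$ converges to some $v_*$. Then $\mathcal J(v_*,u)\le\theta v_*-\Lambda$, which proves the first assertion.

By Lemma 3.4, convex duality and (4.1), we get $\mathcal J=J$ for $u>0$. By Lemma 4.1, $\Gamma<0$ near $\alpha=\pi$, so $F(0)>0$. Monotonicity then gives $\mathcal J(v,0)\ge\lim_{u\downarrow0}F(uv)/u^2=\infty$. ∎

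*Proof of Theorem 2.3.* Convexity and monotonicity of $J$ follow from Lemma 3.4 and Proposition 6.1. That proposition also shows that $\Gamma$ is a convex function of $\vartheta$. Its derivative $s(\alpha)$ is analytic, with limits $-\infty$ and $\kappa$, so it is strictly increasing.

Hence the supremum defining $F(s(\alpha))$ is attained at $\alpha$, and $F'(s(\alpha))=\vartheta(\alpha)<0$. For $s\ge\kappa$, the supremum is the limit as $\alpha\to\pi$, which is $0$. This proves part 1 and identifies the zero set.

By Lemma 4.1(2), $\kappa-s\sim\kappa\beta^2/3$ and $F'(s)\sim-\beta^3/(3\pi)$. Integration gives part 2. Part 3 follows from Lemma 4.1(3).

For $p=1$ we have exactly $s=\beta\cot\beta$ and $F'(s)=\beta(s-1)/\pi$. Since $ds/d\beta=(s-s^2-\beta^2)/\beta$, the expression in part 4 has this derivative. It also vanishes at $\beta=0$. ∎

## 7. Proof of Theorem 2.2

By (3.2), we may work with $y^N$ on $\Omega_N$. We prove exponential tightness and matching bounds for small balls. Together these give the full principle with a good rate function.

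### 7.1. Exponential tightness

Let $f=\arctan y^N(\cdot,x)$ and $\omega_x=N^{-1}\omega(W_{\lceil Nx\rceil},\delta N)$. By (3.1), $f$ decreases by at most $\omega_x$ over any interval of length at most $\delta$. Hence, for $t\in[k\delta,(k+1)\delta]$,
$$|f(t)-f(k\delta)|\le f((k+1)\delta)-f(k\delta)+2\omega_x.$$
Integrate and use Lemma 3.3. Given $A,\eta>0$ and taking $\delta$ small, outside an event of probability $e^{-AN^2}$ the function $y^N$ is within $\eta$ of a function that is nondecreasing in $x$ and constant on each time interval of the grid. Such functions form a compact subset of $\mathcal H$. This implies exponential tightness [FK, Lemma 3.3].

### 7.2. The upper bound

We show that
$$\lim_{r\downarrow0}\limsup_{N\to\infty}N^{-2}\log\mathbb P(d(y^N,h)<r)\le-I(h). \tag{7.1}$$
This is immediate if $h$ is not nondecreasing in $x$, so assume that it is.

**Inadmissible $h$.** Put
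$$\mathcal Q_\tau(h)=\tau^{-2}\iint_D\big((h(t-\tau,x)-h(t,x))^+\big)^2\,dt\,dx,$$
where equal infinite values contribute $0$. Define $\mathcal Q_\tau(y^N)$ in the same way, using its own initial profile.

If $\sup_\tau\mathcal Q_\tau(h)<\infty$, then $h$ is bounded below by an $L^2$ function, and a weak limit of the negative parts of the difference quotients serves as $a$ in Definition 2.1. So for inadmissible $h$ and any $A$, there is $\tau$ with $\mathcal Q_\tau(h)>A$. By Fatou's lemma, $d(y^N,h)<r$ implies $\mathcal Q_\tau(y^N)>A$ for small $r$ and large $N$.

By (3.1) and (3.4), $N^2\mathcal Q_\tau(y^N)$ is bounded by an average, over shifts of a time grid, of weighted sums of squares of independent standard normal variables. The weights are at most $1$ and have sum $O(N)$. Jensen's inequality gives $\mathbb E\exp(N^2\mathcal Q_\tau(y^N)/4)\le e^{O(N)}$. The left side of (7.1) is thus at most $-A/4$, for every $A$.

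**Admissible $h$.** Fix $A$ and a small $\varepsilon>0$. Let $z\in D$ be a point where $h$ is finite and approximately differentiable, with gradient $(v,u)$ and tangent plane $g$. Put $\eta=\varepsilon/(1+|v|+u)$.

Let $Q$ be a square of side $\rho$ centred at $z$. Its microscopic side is $m=N\rho$. Obtain $Q'$ and $Q''$ from $NQ$ by removing margins of width $\eta m$ and $2\eta m$.

Call an index of $Q'$ *regular* if $\omega(W_j,\delta m)\le\varepsilon m$ on the time interval of $NQ$. By Lemma 3.3, we can choose $\delta\le\eta$, independently of $\rho$, so that all but $\eta m/2$ indices are regular outside an event of probability $e^{-Am^2}$. We arrange that this holds even with $\varepsilon/2$ in place of $\varepsilon$.

For small $\rho$, and $y^N$ close enough to $h$, we have $|y^N-g|\le2\varepsilon\rho$ outside a subset of $Q$ of measure $\eta\delta\rho^2/4$. Suppose that all but $\eta m/2$ indices are regular, and take $(t,j)\in Q''$. There must be a regular index $j'\in[j-\eta m,j]$ and a time $t'\in[t-\delta m,t]$ at which this bound holds. Then
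$$Y_j(t)\ge Y_{j'}(t)\ge Y_{j'}(t')-\varepsilon m\ge Ng(t/N,j/N)-4\varepsilon m.$$
A larger index and a later time give the matching upper bound. So either $\mathcal E(v,u,5\varepsilon)$ holds on $Q''$, or there are too many irregular indices.

Now delete from $W$ all $B_k$ with index above $NQ$. On $\Omega_N$, the change on $Q'$ is at most $1$ and is annihilated by $\mathcal D$. It therefore changes the constants in both alternatives by $o(1)$. After this deletion, the events attached to disjoint squares are independent. For finitely many disjoint squares $Q_i$ of this kind, with centres $z_i$, the left side of (7.1) is consequently at most
$$-(1-4\varepsilon)^2\sum_i|Q_i|\,\big(A\wedge\mathcal J_{6\varepsilon}(\nabla h(z_i))\big).$$
Take the centres among the Lebesgue points of $\mathbf 1_{\{h<\infty\}}\,(A\wedge\mathcal J_{6\varepsilon}(\nabla h))$. By Vitali's covering theorem, the sum can be made at least the integral of this function minus $\varepsilon$. Let $\varepsilon\downarrow0$ and $A\uparrow\infty$. Monotone convergence and Proposition 6.1 give (7.1).

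### 7.3. The lower bound

Let $I(h)<\infty$.

**Step 1: smoothing.** For large $M$, put $h_M=h\wedge(M+\kappa t+x)$. The singular parts of both its derivatives are nonnegative. Almost everywhere in $D$, its gradient is either $\nabla h$ or $(\kappa,1)$, and $J(\kappa,1)=0$.

Let $\phi_\delta$ be a nonnegative mollifier supported in $(-\delta,\delta)^2$. On $D'=[0,T]\times[0,1-4\delta]$, define
$$g(t,x)=(h_M*\phi_\delta)(t-\delta,x+2\delta)+\varepsilon(1+x).$$
This function is smooth, with $\partial_xg\ge\varepsilon$. For large $N$ we have $g(0,x)\ge h_0(x+\delta)+\varepsilon\ge y^N(0,x)$. Monotonicity of $J$ and Jensen's inequality give
$$\iint_{D'}J(\nabla g)\le I(h)+2\delta J(0,\varepsilon).$$
As $\delta\to0$, then $\varepsilon\to0$, then $M\to\infty$, we have $g\to h$ in measure and $g(0,\cdot)\to h_0$ in $L^1$.

**Step 2: a supersolution near $g$.** Fix $g$ and $\eta>0$. Constants may now depend on $g$. Put $n=(1-4\delta)N$ and $\hat g_j(t)=Ng(t/N,j/N)$, so that $\mathcal D\hat g\ge0$ for large $N$.

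Cover $\{1,\dots,n\}\times[0,NT]$ by squares of side $\rho N$. On each square, $\hat g$ is within $C\rho^2N$ of a tangent plane. Require $\mathcal E_{\rho N}(\nabla g,\rho)$ on each. By Lemma 3.2, there is then a supersolution within $C\rho N$ of $\hat g$.

Let $\mathcal B$ be the event that some supersolution $S$ is within $\eta^2N$ of $\hat g$. Use positive correlation and (3.5), and let $\rho\to0$. This gives
$$\liminf_{N\to\infty}N^{-2}\log\mathbb P(\mathcal B)\ge-\iint_{D'}J(\nabla g). \tag{7.2}$$

**Step 3: making the solution follow $g$.** Divide the indices into at most $1/\eta$ blocks of length $\eta N$, discarding an incomplete last block. By Lemma 3.3, there is $\delta'>0$ such that, outside an event negligible compared with $\mathcal B$, each block contains an index $j$ with $\omega(W_j,\delta'N)\le\eta^2N$. Select one such index in each block.

For a selected index, $W_j$ is within $2\eta^2N$ of a piecewise linear function $w_j$ that starts at $0$, has mesh $\delta'N$, and has increments in $\eta^2N\{0,\pm1,\pm2\}$. There are only polynomially many choices of these indices and functions. Thus (7.2) holds for a subevent $\mathcal B'$ on which they are fixed.

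For each selected $j$, add $\pi_j=\hat g_j-\hat g_j(0)-w_j$ to $W_j$, leaving the other coordinates of $W$ unchanged. This amounts to adding $\pi_j/(1-\sigma)$ to $B_j$ and $-\sigma\pi_j/(1-\sigma)$ to $B_{j-1}$. The squared Cameron–Martin norm of this shift is $O(N)$. By Hölder's inequality, the shifted event has probability at least $(e^{-O(N)}\mathbb P(\mathcal B'))^c$ for every $c>1$. So it satisfies (7.2), and so does its intersection with $\Omega_N$.

On this event, write $W$ and $Y$ for the shifted field and its solution. At the selected indices,
$$|\hat g_j(0)+W_j-\hat g_j|\le2\eta^2N. \tag{7.3}$$
Replace $S_j$ by $\hat g_j(0)+W_j$ at these indices. This violates $\mathcal DS\ge0$ by at most $6\eta^2N$, at no more than $3/\eta$ indices. Repair it by (3.3), and add $\eta^2N+N^5\sigma^{n-j}$. Lemma 3.1 then gives
$$Y_j\le\hat g_j+C\eta N\qquad\text{for }j\le n-\sqrt N.$$

In the other direction, $Y_j\ge Y_j(0)+W_j$ by (3.1). Combining this with (7.3) and monotonicity in $j$ gives
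$$y^N(t,x)\ge g(t,x)-g(0,x)+y^N(0,x-2\eta)-C\eta\qquad\text{for }(t,x)\in D',\ x>2\eta.$$
Consequently, on an event satisfying (7.2),
$$\iint_{D'}|\arctan y^N-\arctan g|\le T\|g(0,\cdot)-h_0\|_{L^1(0,1-4\delta)}+C\eta+o(1).$$
Let $\eta\to0$ and use Step 1. Every neighbourhood of $h$ has probability at least $\exp(-N^2(I(h)+o(1)))$. This completes the proof of Theorem 2.2. ∎

*Proof of Corollary 2.4.* Let $X^\infty$ be the infinite system, and let $X$ be the $N$-particle system with the same initial positions and driving paths. By [BBR1, Lemma 3.4], $X_j^\infty\le X_j$. Telescoping gives
$$\sum_{j\le N}\sigma^j(X_j-X_j^\infty)=\sigma^NqL_N^\infty.$$
The estimate [BBR1, Lemma 6.5(i)] implies
$$qL_N^\infty(NT)\le3\sum_{j\ge1}\sigma^j\sum_{k\le N+j}\ \sup_{t\le NT}|B_k(t)|,$$
which is at most $N^4$ on $\Omega_N$ for large $N$. Hence $0\le X_j-X_j^\infty\le1$ for $j\le N-\sqrt N$. The two height functions are therefore exponentially equivalent at speed $N^2$. ∎

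## References

[AFP] L. Ambrosio, N. Fusco, D. Pallara. *Functions of Bounded Variation and Free Discontinuity Problems.* Oxford, 2000.

[BBR1] S. Banerjee, A. Budhiraja, P. Rudzis. Strong existence, pathwise uniqueness and chains of collisions in infinite Brownian particle systems. arXiv:2501.07840.

[BBR2] S. Banerjee, A. Budhiraja, P. Rudzis. Bi-infinite systems of singularly interacting Brownian particles and the KPZ equation. arXiv:2607.05671.

[BGS] R. Basu, S. Ganguly, A. Sly. Upper tail large deviations in first passage percolation. *Comm. Pure Appl. Math.* 74 (2021).

[BIK] N. Bogoliubov, A. Izergin, N. Kitanine. Correlation functions for a strongly correlated boson system. *Nuclear Phys. B* 516 (1998).

[Bo] C. Borell. Convex measures on locally convex spaces. *Ark. Mat.* 12 (1974).

[BS] D. Bukman, J. Shore. The conical point in the ferroelectric six-vertex model. *J. Stat. Phys.* 78 (1995).

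[CY] H. Chen, D. Yao. *Fundamentals of Queueing Networks.* Springer, 2001.

[DA] B. Derrida, C. Appert. Universal large-deviation function of the Kardar–Parisi–Zhang equation in one dimension. *J. Stat. Phys.* 94 (1999).

[DDV] S. Das, D. Dauvergne, B. Virág. Upper tail large deviations of the directed landscape. arXiv:2405.14924.

[DKKMT] H. Duminil-Copin, K. Kozlowski, D. Krachun, I. Manolescu, T. Tikhonovskaia. On the six-vertex model's free energy. *Comm. Math. Phys.* 395 (2022).

[DL] B. Derrida, J. Lebowitz. Exact large deviation function in the asymmetric exclusion process. *Phys. Rev. Lett.* 80 (1998).

[DLM] S. Das, Y. Liao, M. Mucciconi. Lower tail large deviations of the stochastic six vertex model. Preprint, 2024.

[FK] J. Feng, T. Kurtz. *Large Deviations for Stochastic Processes.* AMS, 2006.

[GKW] J. de Gier, R. Kenyon, S. Watson. Limit shapes for the asymmetric five vertex model. *Comm. Math. Phys.* 385 (2021).

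[GZ] A. Guionnet, O. Zeitouni. Large deviations asymptotics for spherical integrals. *J. Funct. Anal.* 188 (2002).

[HR] J. M. Harrison, M. Reiman. Reflected Brownian motion on an orthant. *Ann. Probab.* 9 (1981).

[KPS] I. Karatzas, S. Pal, M. Shkolnikov. Systems of Brownian particles with asymmetric collisions. *Ann. Inst. H. Poincaré Probab. Statist.* 52 (2016).

[LK] D.-S. Lee, D. Kim. Large deviation function of the partially asymmetric exclusion process. *Phys. Rev. E* 59 (1999).

[OT] S. Olla, L.-C. Tsai. Exceedingly large deviations of the totally asymmetric exclusion process. *Electron. J. Probab.* 24 (2019).

[P] L. Petrov. Parameter permutation symmetry in particle systems and random polymers. *SIGMA* 17 (2021).

[QT] J. Quastel, L.-C. Tsai. Hydrodynamic large deviations of TASEP. arXiv:2104.04444.

[Sc] H. Schaefer. *Banach Lattices and Positive Operators.* Springer, 1974.

[SS] T. Sasamoto, H. Spohn. Point-interacting Brownian motions in the KPZ universality class. *Electron. J. Probab.* 20 (2015).

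[Su] M. Suzuki. Transfer-matrix method and Monte Carlo simulation in quantum spin systems. *Phys. Rev. B* 31 (1985).

[V] S. R. S. Varadhan. Large deviations for the asymmetric simple exclusion process. *Adv. Stud. Pure Math.* 39 (2004).

[Ve] J. Verges. Large deviation principle at speed $n^d$ for the random metric in first-passage percolation. Preprint, 2024.

[W] T. Weiss. Upper tail large deviations for Brownian motions with one-sided collisions. arXiv:2503.15018.

[WFS] T. Weiss, P. Ferrari, H. Spohn. *Reflected Brownian Motions in the KPZ Universality Class.* Springer, 2017.

[WW] D. Wang, D. Waugh. The transition probability of the $q$-TAZRP ($q$-bosons) with inhomogeneous jump rates. *SIGMA* 12 (2016).

[YY] C. N. Yang, C. P. Yang. Thermodynamics of a one-dimensional system of bosons with repulsive delta-function interaction. *J. Math. Phys.* 10 (1969).
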